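# Planar first-passage percolation with a columnar defect

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study first-passage percolation on $\mathbb Z^2$ in which the weights along one axis are replaced by stochastically smaller ones. The bulk weights have a log-concave density on $[0,1]$ that is positive at zero, for instance the uniform density. We prove that if the limit shape is curved in the direction of the axis, then every such defect, however weak, strictly lowers the time constant. The proof uses no exact formula, no scaling limit and no assumed fluctuation bound.

## 1. Preliminary remarks and statement of the result

A defect confined to one column of a growing interface has to compete with the fluctuations of the bulk, and it is not clear whether a weak one leaves any macroscopic trace. Beffara, Sidoravicius and Vares [5] exhibited a model, randomized polynuclear growth, whose speed changes only above a positive threshold. They also recorded the question for first-passage percolation (FPP): does shortening the passage times along an axis always change the limit shape?

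The same question for the totally asymmetric exclusion process is the slow bond problem of Janowsky and Lebowitz [11]. Basu, Sidoravicius and Sly [4] solved it by showing that every defect matters in exponential and Poissonian last-passage percolation. Their proof rests on estimates from the exact solution of these models. For FPP and for directed polymers the problem was studied in [1] and [2], and the effect of a weak defect was left open.

We treat undirected FPP on the square lattice. The edges carry independent weights $\tau_e$ with distribution function $F$, and we assume:

**(A)** $F$ has a log-concave density $\varphi$ with support $[0,1]$, and $\varphi(0+)>0$.

Let $T(\gamma)$ be the total weight of a path, and $T(z,z')$ its minimum over paths from $z$ to $z'$. By the shape theorem [7], $T(0,z)$ is asymptotic to a norm $\mu(z)$. Write $\mu=\mu(1,0)$. Our second assumption is the usual curvature condition (see [13]), in the direction of the axis only:

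**(C)** There is $c_0>0$ such that $\mu(1,v)\ge\mu+c_0v^2$ for $|v|\le1$.

We introduce the defect by giving the edges of the horizontal axis another law $F'$ on $[0,\infty)$, with $F'\ge F$ pointwise. Let $T^0$ be the new passage time, and put $\mu'=\lim T^0(0,ne_1)/n\le\mu$.

**Theorem 1.** *Assume (A) and (C). If $F'\ne F$, then $\mu'<\mu$.*

Thus the critical strength of the defect is zero. Cutting a geodesic at its last visit to the axis shows that the new limit shape is the convex hull of the old one and the points $\pm e_1/\mu'$ (compare [1]). So the defect always creates facets.

Condition (C) is a hypothesis here, and we do not prove it. It has long been conjectured. According to [15, Section 1.2], Theorem A of the recent unrefereed draft [18] asserts that $v\mapsto\mu(1,v)$ has second derivative bounded below on $[-1,1]$, for a class of laws containing (A). That assertion implies (C) and would make Theorem 1 unconditional. We have not verified it and do not use it. Our argument also does not cover unbounded weights, and it gives no estimate of $\mu-\mu'$.

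**Comment.** Heuristically, a geodesic of length $n$ wanders over $n^{2/3}$ rows and shares about $n^{1/3}$ edges with each. A defect of strength $\varepsilon$ thus saves about $\varepsilon n^{1/3}$, whereas $\mathbb ET(0,ne_1)-\mu n$ is itself of order $n^{1/3}$. One must therefore add up savings from many scales. The plan of doing so on a randomly placed row, by detours built from fast paths and barriers, comes from [4]. The new point is to carry it out from (C) alone. Log-concavity lets us tune a detour so that the geodesic narrowly declines it, and the assumption $\mu'=\mu$ itself supplies the barriers and connections that [4] obtains from exact formulas.

We also need upper bounds of order $n^{1/3}$ on the fluctuations, for which we claim no priority. Such a bound is stated for smooth planar metrics in the draft [19] (see [16]), whose title suggested the two-source comparison in Lemma 2. Convergence to the directed landscape has also been announced by Armstrong and by Bou-Rabee, Yang and Zhang (see [12]). We know these works only through the cited accounts, and we prove the bounds we need. The argument for Lemma 3 is related to the smoothing inequality of [8].

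**Structure of the paper.** Section 2 fixes notation and constructs the defect. Section 3 treats the homogeneous model. Section 4 derives consequences of $\mu'=\mu$, and Section 5 turns them into a contradiction.

## 2. Construction of the model: scores, crossings and the defect

### 2.1 Scores and crossings

A vertex $(t,y)$ lies in *column* $t$ and *row* $y$, and $L_t$ denotes column $t$. Paths may repeat edges, which are then counted with multiplicity. For a path $\gamma$ from $(t,y)$ to $(t',y')$, define its *score* and its *shift* by
$$X(\gamma)=\mu\,(t'-t)-T(\gamma),\qquad \Delta(\gamma)=y'-y.$$
Its *height* $\operatorname{ht}(\gamma)$ is the difference between its highest and lowest rows. Let $X(z,z')$ be the best score from $z$ to $z'$. Optimal paths are almost surely unique.

A *crossing* of $[a,b]$ is a path in $[a,b]\times\mathbb Z$ that starts on $L_a$ and stops at its first visit to $L_b$. Crossings of consecutive intervals use disjoint sets of edges. If $t_0<\dots<t_k$, any path from $L_{t_0}$ to $L_{t_k}$ *splits* as
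$$\beta_0\gamma_0\beta_1\cdots\gamma_{k-1}\beta_k.$$
Here $\gamma_j$ is the crossing of $[t_j,t_{j+1}]$ that ends at the first visit to $L_{t_{j+1}}$, and the *return* $\beta_j$ starts and ends on $L_{t_j}$. Returns have nonpositive score.

We write $s_n=n^{1/3}$ and $w_n=n^{2/3}$. Constants $c,C>0$ may depend on $F$, $F'$ and parameters already fixed, but never on the scale. We omit harmless integer parts.

### 2.2 Standard tools

Increasing and decreasing events refer to the weights. We use the Harris inequality [9] and the BK inequality [6, 3].

Since $\varphi$ is bounded, a first moment bound gives $\kappa\in(0,1)$ with the following property. The probability that some self-avoiding path of $k$ edges from a given vertex has weight at most $\kappa k$ is at most $e^{-k}$. Hence $\zeta(z)=\sup_{z'}(\kappa\|z'-z\|_1-T(z,z'))$ satisfies $\mathbb P(\zeta(z)\ge r)\le Ce^{-r}$, and every path satisfies
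$$T(\gamma)\ge\kappa\operatorname{diam}(\gamma)-\max_{z\in\gamma}\zeta(z).\tag{2.1}$$
The increasing event $\Omega_n=\{\zeta\le\log^2n\text{ on }[-n^2,n^2]^2\}$ has probability tending to one.

Call an event *convex* if it is a countable intersection of closed half-spaces, each involving finitely many weights. If $\mathcal U$ is convex and $G$ is the supremum of a family of scores (plus constants), Prékopa's theorem [14] gives:
$$t\mapsto\mathbb P(\mathcal U\cap\{G\le t\})\ \text{ is log-concave.}\tag{2.2}$$
In particular, if $\mathbb P(G>-s)\ge\alpha$ and $\mathbb P(G>s)\le\alpha/2$, then
$$\mathbb P(G\le-rs)\le e^{-\alpha(r-1)/4}\qquad(r\ge1).\tag{2.3}$$
Finally, a log-concave density has nondecreasing hazard rate, so
$$\mathbb P(\tau_e>t)\le\varphi(t)/\varphi(0+)\qquad(0<t<1).\tag{2.4}$$

### 2.3 The defect

Assume $F'\ne F$. The quantile coupling gives a function $\rho\ge0$ such that $\tau_e-\rho(\tau_e)$ has law $F'$, with $\mathbb P(\rho(\tau_e)\ge\rho_0)>0$ for some $\rho_0>0$. Let $\rho_y(\gamma)$ be the sum of $\rho(\tau_e)$ over the horizontal edges of $\gamma$ in row $y$. Then
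$$T^y(z,z')=\min_\gamma\big(T(\gamma)-\rho_y(\gamma)\big)$$
is the passage time with the defect moved to row $y$.

**Lemma 1.** *There is $\beta>0$ such that the following holds with probability tending to one. Every path in $[-n^2,n^2]^2$ with horizontal displacement at least $n$ can be replaced by a path $\tilde\gamma$ with the same endpoints and no smaller score, lying within distance $n^{0.6}$ of it, such that $\sum_y\rho_y(\tilde\gamma)\ge\beta n$.*

*Proof.* We apply Jacquet's pattern theorem [10] to a single horizontal edge. It states that, for any set $I$ with $\mathbb P(\tau_e\in I)>0$, the geodesic from $0$ to $z$ has at least $c\|z\|_1$ horizontal edges with weight in $I$, except with probability $Ce^{-c\|z\|_1}$. Take $I=\{\rho\ge\rho_0\}$.

Cut the path each time it has moved by $\lceil\sqrt n\rceil$ in sup norm from the previous cut, and replace each piece by a geodesic. There are at least $\sqrt n/2$ complete pieces. A union bound over their possible endpoints gives the estimate on $\rho$, and (2.1) gives the estimate on the distance. ∎

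## 3. Behavior of the homogeneous model

Put $p_0=\min(c_0,\kappa/2)$ and $C_1=1/(4c_0)$. By (C) and convexity,
$$\mu t-\mu(t,y)+py\le C_1p^2t\qquad(t\ge0,\ |p|\le p_0).\tag{3.1}$$
For $|p|\le p_0$, let $h_n^p(x)$ be the maximum of $X(\gamma)+p\Delta(\gamma)$ over crossings of $[0,n]$ from $(0,x)$. This is stationary in $x$ and convex in $p$. Write $h_n^p=h_n^p(0)$, and note that $-n\le h_n^p\le\mu n+\zeta(0)$. A crossing that attains $h^0_n(x)$ is called *optimal*.

### 3.1 Two sources

**Lemma 2.** *For all $n,w\ge1$, $r\ge0$ and $|p|\le p_0$,*
$$\mathbb P\Big(\max_{|x|\le w}|h_n^p(x)-h_n^p(0)|\ge r\sqrt w\Big)\le Ce^{-cr^2}.$$

*Proof.* The variable $B_x=h_n^p(x)-h_n^p(0)$ is centered, and $|B_x|\le2|x|$. We show that for $x\ge1$ and every continuous $g\ge0$,
$$\int g(a)\,\big[\mathbb E(B_x-a)_+-\mathbb E(B_{x-1}-a)_+\big]\,da\le C\,\mathbb Eg(B_x).\tag{3.2}$$
For $g(a)=\lambda^2\cosh\lambda a$, this reads $m_x-m_{x-1}\le C\lambda^2m_x$, where $m_x=\mathbb E\cosh\lambda B_x$. So $m_x\le e^{2C\lambda^2x}$ for small $|\lambda|$. Since $|B_x|\le2x$, it follows that $\mathbb P(|B_x|\ge r\sqrt x)\le Ce^{-cr^2}$ for all $r$, and dyadic chaining gives the lemma.

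*A competition.* Work in the graph $[0,n]\times\mathbb Z$ without the vertical edges of $L_n$. Start an infection of type 1 from $z_1=(0,0)$ at time $d_1=0$, and one of type 2 from $z_2=(0,x)$ at time $d_2=a+px$. A vertex $z$ is infected at time $\mathsf t(z)=\min_i(d_i+T(z_i,z))$, and takes the type that attains the minimum. For almost every $a$ there are almost surely no ties.

A crossing from $z_i$ to $(n,y)$ has *cost* $d_i+T-py$. Let $U_i$ be the least such cost. Then $U_1-U_2=B_x-a$, so
$$\min(U_1,U_2)=U_1-(B_x-a)_+.$$
Let $\gamma$ be the crossing that attains this minimum. All its vertices have the same type. A *contact* is a vertical edge $(z',z)$ such that $z\in\gamma$, the vertex $z'$ has the other type, and $\mathsf t(z')<\mathsf t(z)$. Let $N(a)$ be the number of contacts.

*Moving the second source.* Reveal each weight when the first endpoint of its edge is infected, and give the edge the type of that endpoint. Build a new environment by copying the weight of a type 1 edge $e$ to $e$, and that of a type 2 edge $e$ to $e-e_2$, unless the destination is already filled. Fill the remaining edges with fresh weights. Each destination is chosen before the weight is seen, so the new environment is i.i.d. with law $F$.

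Suppose that an edge $(v,v')$ of $\gamma$, traversed in this order, is not copied. Then a vertical translate of it by one unit, of the other type, was revealed before time $\mathsf t(v)$. That translate was revealed from an endpoint outside $L_n$, so there is a contact at $v$ or at $v'$. Hence at most $2N(a)$ edges of $\gamma$ are not copied.

In the new environment, start type 2 from $(0,x-1)$ at time $a+p(x-1)$. The copy of $\gamma$ then costs at most $\min(U_1,U_2)+2N(a)$, because weights are at most one. Taking expectations,
$$\mathbb E(B_x-a)_+-\mathbb E(B_{x-1}-a)_+\le2\,\mathbb EN(a).\tag{3.3}$$

*Counting contacts.* Fix $e=(z',z)$ and all weights other than $\tau_e$. Suppose that $e$ is a contact and $\gamma$ has type 1. Neither $\gamma$ nor the path that infects $z'$ uses $e$. Therefore
$$\theta:=\mathsf t(z)-\mathsf t(z')=T^\circ(z_1,z)-T^\circ(z_2,z')-a-px,$$
where $T^\circ$ is computed without $e$. The right side does not involve $\tau_e$, and $0<\theta<\tau_e$.

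Now lower $\tau_e$ to $\theta$. No infection time changes, and type 2 can attain the minimal cost by going to $z'$, crossing $e$ and following $\gamma$. So in the modified configuration $B_x=a$. Moreover the following event $\mathcal M_e$ occurs there: a cheapest crossing from $z_2$ first meets a cheapest crossing from $z_1$ at $z$, arriving through $e$.

Given the other weights, $\tau_e>\theta$ has probability at most $\varphi(\theta)/\varphi(0+)$, by (2.4). Changing variables from $a$ to $\theta$, we get
$$\int g(a)\,\mathbb P(e\text{ is a contact},\ \gamma\text{ has type }1)\,da\le\frac{\mathbb E[g(B_x);\mathcal M_e]}{\varphi(0+)}.$$
The events $\mathcal M_e$ are almost surely disjoint, since cheapest crossings are unique. Summing over $e$, and exchanging the types, gives $\int g(a)\,\mathbb EN(a)\,da\le2\,\mathbb Eg(B_x)/\varphi(0+)$. With (3.3), this proves (3.2). ∎

### 3.2 Tail bounds

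The next lemma is the only place where (C) enters directly.

**Lemma 3.** *If $|p|\le p_0/2$ and $r\ge\max(1,4C_1p^2w_n)$, then $\mathbb P(h_n^p\ge rs_n)\le Ce^{-cr}$.*

*Proof.* Put $\delta=r/w_n$. If $\delta>2\mu$, use $h_n^p\le\mu n+\zeta(0)$. Otherwise choose $\eta=c\sqrt\delta\le p_0/2$ with $C_1(|p|+\eta)^2\le\delta$, which is possible because $\delta\ge4C_1p^2$.

Fix $L$. Let $\alpha$ be the probability that there is a crossing of $[0,n]$ from the origin with at most $L$ edges, $X+p\Delta\ge\delta n$ and $\Delta\ge0$. We show that $\alpha\le e^{-cr^{3/2}}$. Letting $L\to\infty$, and treating $\Delta\le0$ by reflection, then proves the lemma.

Let $N=kn$ with $k\to\infty$. Let $A$ be the event that some path $\gamma$ from the origin is a concatenation of $k$ such crossings of successive intervals. By independence, $\mathbb P(A)\ge\alpha^k$. On $A$ we have $h_N^p(0)\ge\delta N$. Also, every vertex $z=(t,y)$ of $\gamma$ has $y\ge-L$, and the part of $\gamma$ up to $z$ has $X+p\Delta\ge\delta t-CL$.

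Put $x=-\lceil\sqrt\delta N\rceil$ and fix a small $\varepsilon>0$. Let $D$ be the event that some path from $(0,x)$ to a column $t\in[0,N]$ has $X+p'\Delta>C_1p'^2t+\varepsilon N$, with $p'=p$ or $p'=p+\eta$. By the shape theorem, (3.1) and (2.1), $\mathbb P(D)\to0$.

Suppose that $A$ occurs, but that $A$ and $D$ do not occur disjointly. Let $\gamma'$ attain $h_N^p(x)$. If $\gamma'$ does not meet $\gamma$, then $h_N^p(x)\le\delta N/4+\varepsilon N$. Otherwise, let $z=(t,y)$ be its first vertex on $\gamma$. The part of $\gamma'$ up to $z$ has
$$X+p\Delta\le\delta t+\varepsilon N-\eta(y-x).$$
Replacing this part by the part of $\gamma$ up to $z$ gives
$$h_N^p(0)-h_N^p(x)\ge\eta(|x|-L)-\varepsilon N-CL.$$
In both cases $h_N^p(0)-h_N^p(x)\ge c\delta N$, if $\varepsilon$ is small and $k$ is large. By Lemma 2 and the BK inequality,
$$\mathbb P(A)\le Ce^{-c\delta^{3/2}N}+\mathbb P(A)\,\mathbb P(D).$$
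Take $k$-th roots and use $\delta^{3/2}n=r^{3/2}$. ∎

**Lemma 4.** *For all $n\ge1$ and $r\ge0$, $\mathbb P(h_n^0\le-rs_n)\le Ce^{-cr}$.*

*Proof.* We may assume that $n$ is large. Put $q=1/s_n$, and let $\tilde h(y)$ be the best score of a crossing of $[n,n+m]$ from $(n,y)$. By Lemma 2 and the tail of $\zeta$, the variables
$$Z_1=\sup_y\big(\tilde h(y)-\tilde h(0)-q|y|\big),\qquad Z_2=\sup_y\big(\zeta(n,y)-q|y|\big)$$
have expectation at most $C/q$, uniformly in $m$.

Split a crossing of $[0,n+m]$ from the origin into a crossing $\gamma_0$ ending at $(n,y)$, a return ending at $(n,y')$, and a crossing of $[n,n+m]$. The return has score at most $\zeta(n,y)-q|y'-y|$. So the total score is at most $X(\gamma_0)+2q|y|+\tilde h(0)+Z_1+Z_2$, and
$$\mathbb Eh^0_{n+m}-\mathbb Eh_m^0\le\mathbb E\max(h_n^{2q},h_n^{-2q})+Cs_n.$$
The same bounds, applied to the geodesic from $0$ to $me_1$, give $\mathbb EX(0,me_1)\le\mathbb Eh_m^0+Cs_n$. Hence $\liminf_m\mathbb Eh_m^0/m\ge0$. Summing over $m=n,2n,\dots$ therefore yields $\mathbb E\max(h_n^{2q},h_n^{-2q})\ge-Cs_n$.

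By convexity in $p$,
$$h_n^0\ge2\max(h_n^{2q},h_n^{-2q})-\max(h_n^{4q},h_n^{-4q}).$$
With Lemma 3, this gives $\mathbb E|h_n^0|\le Cs_n$. Now apply (2.3). ∎

### 3.3 Uniform bounds

Let $d(\gamma)$ be the distance from $\gamma$ to row $0$. Let $\xi_n$ be the least nonnegative number such that every path in the slab $[0,n]\times\mathbb Z$ satisfies
$$\frac{X(\gamma)}{s_n}\le\xi_n+\frac{d(\gamma)-\operatorname{ht}(\gamma)}{w_n}.\tag{3.4}$$
It depends only on the weights in the slab, and the events $\{\xi_n\le K\}$ are increasing.

**Proposition 1.** *The following hold for all large $n$.*

*(a) $\mathbb P(\xi_n\ge r)\le Ce^{-cr}$.*

*(b) Given $K,\alpha>0$, there is $K'$ such that, with probability at least $1-\alpha$, every $(t,y)$ with $0\le t<n$ and $|y|\le Kw_n$ is the start of a crossing of $[t,n]$ with score at least $-K's_n$.*

*Proof.* Put $q=1/s_n$. For a dyadic interval $I\subset[0,n]$ of length $m$, let $h_I^p$ be the corresponding translate of $h_m^p$. Apply Lemmas 2–4 in windows of $w_m$ rows. There are at most $Ck(n/m)^2$ pairs of an interval of length $m$ and a window within the rows $|y|\le kw_n$. A union bound thus gives a variable $\xi'\ge1$, with exponential tail uniformly in $n$, such that for all $k\ge1$, all $I$, all $|x|\le kw_n$ and all $t\in[0,n]$,
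$$\max\big(h_I^{2q}(x),\,h_I^{-2q}(x),\,-h_I^0(x)\big)\le s_m\big(\xi'+C\log(kn/m)\big),\qquad\zeta(t,x)\le\xi'+C\log(kn).$$
Every interval with integer endpoints is a union of dyadic intervals, at most two of each length. Along such a decomposition the first bound sums to at most $Cs_n(\xi'+\log k)$.

(a) Consider a path in the slab within the rows $|y|\le kw_n$. If its horizontal displacement is nonpositive, then $X+2q|\Delta|$ is at most the value of $\zeta$ at its start. Otherwise, split it along the dyadic decomposition, and use this bound for the $O(\log n)$ returns. In both cases
$$X+2q|\Delta|\le Cs_n(\xi'+\log k).$$
Now cut any path $\gamma$ in the slab at a highest and a lowest vertex, and apply this to the three pieces with $k=1+\lceil(d(\gamma)+\operatorname{ht}(\gamma))/w_n\rceil$. Since $C\log k\le C'+k$, we obtain $\xi_n\le C\xi'$.

(b) Work on the event $\{\xi'\le r\}$, with $r$ large. Concatenate optimal crossings along the dyadic decomposition of $[t,n]$. As long as these start in the rows $|y|\le kw_n$, the path built so far has score at least $-Cs_n(r+\log k)$. By (3.4), its height is at most $w_n(K+C(r+\log k))$. This is less than $(k-K)w_n$ if $k$ is large, so the next crossing also starts in those rows. ∎

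We record two consequences.

**Subpaths.** Suppose that $\xi_n\le K$, and that a path $\gamma$ in the slab has $d(\gamma)\le Kw_n$ and $X(\gamma)\ge-Ks_n$. By (3.4), $\operatorname{ht}(\gamma)\le3Kw_n$ and every subpath has score at most $5Ks_n$. Subtracting from the total,
$$\text{every subpath of }\gamma\text{ has score at least }-11Ks_n.\tag{3.5}$$

**Gluing.** Let $|y|\le Kw_n$. Suppose that, with probability at least $\alpha$, there is a crossing of $[0,n]$ from the origin with score at least $-Ks_n$ and shift at least $|y|$. This event is decreasing. So is its mirror image, on which a path with such a score ends at $(n,y)$ and starts on $L_0$ in a nonnegative row. By the Harris inequality both occur with probability at least $\alpha^2$, and then the two paths meet.

By (3.5), with probability at least $\alpha^2/2$ their union contains a path from $0$ to $(n,y)$ with score at least $-Cs_n$. Let $G$ be the best score from $0$ to $(n,y)$ within the slab. Since $G\le\xi_ns_n$, (2.3) gives
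$$\mathbb P(G\le-rs_n)\le Ce^{-cr},\tag{3.6}$$
with constants that depend only on $K$ and $\alpha$.

For $y=0$ the hypothesis holds by Lemma 4 and symmetry. Since $\mathbb EX(0,ne_1)\le0$ by subadditivity, we conclude that
$$\mathbb E|X(0,ne_1)|\le Cs_n.\tag{3.7}$$

### 3.4 Narrow paths with small loss

From now on the scales $m,n,\ell,N$, and the numbers $k$ of blocks, are powers of two.

**Lemma 5.** *For every $\varepsilon>0$ there are arbitrarily small $\delta>0$ with the following property. For large $\ell$, with probability at least $c=c(\varepsilon,\delta)$, there is a crossing of $[0,\ell]$ in the rows $|y|\le\delta w_\ell$ with score at least $-\varepsilon s_\ell/\delta$.*

*Proof.* Fix a large $J$. With probability at least $1/2$, the optimal crossing of $[0,Jm]$ from the origin has score at least $-Cs_{Jm}$ and height at most $Cw_{Jm}$. Split it at the multiples of $m$. One of the resulting $J$ crossings has score at least $-CJ^{-2/3}s_m$.

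The possible starting points of this crossing are covered by $CJ^4$ windows of $J^{-2}w_m$ rows. So the maximum of $h_m^0$ over one window is at least $-CJ^{-2/3}s_m$ with probability at least $cJ^{-4}$. By Lemma 2, its oscillation over the window exceeds $J^{-2/3}s_m$ with probability at most $Ce^{-cJ^{2/3}}$. Also $\mathbb P(\xi_m\ge\log^2J)=o(J^{-4})$.

Hence, with probability at least $cJ^{-4}$, there is a crossing of $[0,m]$ from the origin with score at least $-CJ^{-2/3}s_m$ and height at most $Kw_m$, where $K=1+\log^2J$. By symmetry we may also prescribe the sign of its shift.

Concatenate $k$ such crossings, each heading towards row $0$. With probability at least $c(J,k)$ we get a crossing of $[0,\ell]$, $\ell=km$, in the rows $|y|\le2Kw_m=\delta w_\ell$, where $\delta=2Kk^{-2/3}$. Its score is at least $-2CKJ^{-2/3}s_\ell/\delta$. Choose $J$ so that $2CKJ^{-2/3}\le\varepsilon$, and then take $k$ large. ∎

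## 4. Behavior under an invisible defect

In the rest of the paper we assume that $F'\ne F$ and, seeking a contradiction, that $\mu'=\mu$. For each $y$, the sequence $\mathbb ET^y(0,ne_1)$ is subadditive, with growth rate $\mu'$. Therefore
$$\mathbb ET^y(0,ne_1)\ge\mu n\qquad\text{for all }n\text{ and }y.\tag{4.1}$$

**Lemma 6.** *Given $K,\alpha>0$, there is $\delta>0$ such that the following event has probability less than $\alpha$ for large $n$: some path from $0$ to $ne_1$ with score at least $-Ks_n$ contains a crossing of $[0,n/2]$ lying in the rows $|y|\le\delta w_n$.*

*Proof.* Suppose that the probability is at least $\alpha$. By Lemma 1, with probability at least $\alpha/2$ there is a path $\pi$ from $0$ to $ne_1$ with $X(\pi)\ge-Ks_n$ and $\sum_{|y|\le2\delta w_n}\rho_y(\pi)\ge\beta n/2$. On this event, $\mu n-T^y(0,ne_1)\ge X(\pi)+\rho_y(\pi)$. Off it, $\mu n-T^y(0,ne_1)\ge X(0,ne_1)$. Averaging over $|y|\le2\delta w_n$, and using (4.1) and (3.7), we get
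$$0\ge\Big(\frac{\alpha\beta}{20\,\delta}-K-C\Big)s_n.$$
This is false for small $\delta$. ∎

### 4.1 Connections

**Lemma 7.** *Given $K,\alpha>0$, there is $K'$ such that the following holds with probability at least $1-\alpha$ for large $n$. Any two points $(t,y)$, $(t',y')$ of $[0,n]\times[-Kw_n,Kw_n]$ with $t'-t\ge n/4$ are joined, within the columns $[t,t']$, by a path of score at least $-K's_n$.*

*Proof.* We first find crossings with a large shift. By Lemma 4, choose $K_0$ such that $\mathbb P(h_t^0<-K_0s_t)\le1/100$ for all $t\ge1$.

Suppose that the optimal crossing of $[0,m]$ from the origin has height at most $\delta w_m$ with probability at least $9/10$. Glue crossings of such height, with $y=0$, as in Section 3.3. With probability bounded below, this gives a path from $0$ to $me_1$ in the rows $|y|\le\delta w_m$ with score at least $-Cs_m$, where $C$ does not depend on $\delta$. Lemma 6 forbids this for small $\delta$.

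Fix such a $\delta$. By symmetry, with probability at least $1/30$ the optimal crossing visits a vertex $z$ in a row above $\delta w_m/2$, all its subpaths have score at least $-Cs_m$, and $\Omega_m$ occurs. Let $L_t$ be the rightmost column visited up to $z$. The subpath from the first visit to $L_t$ to $z$ has nonpositive horizontal displacement, so its diameter is at most $Cs_m$, by (2.1). Thus there is a crossing of $[0,t]$ from the origin with shift at least $\delta w_m/4$ and score at least $-Cs_m$.

Take the least $t$ for which such a crossing exists. The weights used by crossings of $[t,m]$ are independent of this choice. With conditional probability at least $1/4$, the optimal continuation to $L_m$ has nonnegative shift and score at least $-K_0s_m$. So with probability at least $c$ there is a crossing of $[0,m]$ from the origin with shift at least $\delta w_m/4$ and score at least $-Cs_m$.

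Concatenating $k$ of these gives shift at least $\delta k^{1/3}w_{km}/4$. The hypothesis of the gluing argument therefore holds for every $K$. Consequently, (3.6) holds for $|y|\le Kw_n$, for every $K$.

We now make the estimate uniform. All events below have probability close to one if the constants are large. By Proposition 1(b) and its mirror image, each point of the box has a forward path to $L_n$ and a backward path from $L_0$, of score at least $-Cs_n$. By (3.4), all these paths lie in the rows $|y|<K_1w_n$ for some $K_1$. By (3.6), the successive points $(jn/16,(-1)^jK_1w_n)$, $0\le j\le16$, are joined within their slabs by paths of score at least $-Cs_n$. These form a zigzag.

The interval $[t,t']$ contains two consecutive intervals of the zigzag. The forward path from $(t,y)$ meets the zigzag over the first of them, before going further right. In the same way, the backward path to $(t',y')$ meets it over the second. Join the pieces and apply (3.5). ∎

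### 4.2 Barriers

**Lemma 8.** *Given $A,\delta>0$, there is $c>0$ such that the following holds with probability at least $c$ for large $\ell$. Every path in $[0,\ell]\times[-w_\ell,w_\ell]$ with height at least $\delta w_\ell$, or with horizontal displacement at least $\ell/2$, has score at most $-As_\ell$.*

*Proof.* We claim that there is $a>0$ such that
$$\mathbb P(h_m^0\le-as_m)\ge a\qquad\text{for all large }m.\tag{4.2}$$
Suppose that $\mathbb P(h_m^0\le-s_m/k)\le1/(10k)$, and concatenate $k$ optimal crossings of length $m$. With probability at least $9/10$, the total score is at least $-s_m$. The shifts are i.i.d. and symmetric. The heights have second moment at most $Cw_m^2$, by (3.4) and Lemma 4. By the Kolmogorov and Chebyshev inequalities, with probability at least $9/10$ the path stays in the rows $|y|\le C\sqrt k\,w_m$.

Put $n=2km$, and continue the path to $ne_1$ by Lemma 7. With probability at least $1/2$, we obtain a path of score at least $-Cs_n$ that begins with a crossing of $[0,n/2]$ in the rows $|y|\le Ck^{-1/6}w_n$. The constants do not depend on $k$, so Lemma 6 excludes this for large $k$ and $m$. This proves (4.2).

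By (4.2) and Lemma 2, for a small fixed $\eta$ the increasing event $\{\max_{|x|\le\eta w_m}h_m^0(x)\le-as_m/2\}$ has probability at least $a/2$. Also $\mathbb P(\xi_m\le K_0)\ge1/2$ for some $K_0$.

Let $m=\ell/k$. Intersect $\Omega_\ell$ with enough translates of these two events to cover the rectangle. Their number depends only on $k$, so by the Harris inequality the intersection has probability at least $c(k)$. On it, the following hold inside the rectangle, for some $\theta>0$ independent of $k$.

- A path within one of the $k$ slabs has score at most $(K_0+1)s_m-\operatorname{ht}/s_m$.
- A crossing of one of these slabs also has score at most $-as_m/2$. By a convex combination of the two bounds, its score is at most $-as_m/4-\theta\operatorname{ht}/s_m$.
- A path with nonpositive horizontal displacement has score at most $\log^2\ell-\kappa\operatorname{ht}$.

Split any path, of horizontal displacement $D$, at the multiples of $m$. At most two of its crossings are incomplete, and its height is at most the sum of the heights of the pieces. So for large $\ell$,
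$$X\le Cs_m-\frac a4\,\frac{D_+}{w_m}-\theta\,\frac{\operatorname{ht}}{s_m},$$
with $C$ independent of $k$. If $D\ge\ell/2$, then $D/w_m\ge k^{2/3}s_\ell/2$. If $\operatorname{ht}\ge\delta w_\ell$, then $\operatorname{ht}/s_m\ge\delta k^{1/3}s_\ell$. Take $k$ large. ∎

## 5. Proof of Theorem 1

### Step 1. A detour that the geodesic declines

Given $M\ge1$ and $\varepsilon,\delta>0$, put
$$s=s_\ell,\qquad u=\lceil\delta w_\ell\rceil,\qquad r=\lceil2Ms/\kappa\rceil,\qquad b=\varepsilon\ell/u,\qquad R=[0,\ell]\times[-2u,2u].$$
The *edges of $R$* are those with an endpoint in its interior. The *core* is $[r,\ell-r]\times[-u,u]$, and core edges have both endpoints in it. A *visit* is a path that starts and ends on $\partial R$, lies otherwise in the interior of $R$, and meets the core.

Let $\mathcal G$ be the event that every visit has score at most $-Ms$, and that some path made of edges of $R$ joins its left side to its right side with score at least $-b$.

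**Proposition 2.** *Given $M$ and $\varepsilon$, there are $\delta\in(0,1/4)$ and $c>0$ such that, for large $\ell$, we have $b\ge Ms$ and*
$$\mathbb P(\mathcal U\cap\mathcal G)\ge c\,\mathbb P(\mathcal U)$$
*for every increasing convex event $\mathcal U$ that depends only on the non-core edges of $R$.*

*Proof.* Note that $b/s\to\varepsilon/\delta$. Take $\delta$ from Lemma 5, applied with $\varepsilon/17$, and so small that $b\ge32(Ms+r)$ for large $\ell$. A piece of horizontal displacement $r$ has score at most $r$. So by Lemma 5, the event $\mathcal H$ that the core contains a crossing of $[r,\ell-r]$ of score at least $-b/8$ has probability at least some $a>0$.

Let $Y$ be the best score of a crossing of $[r,\ell-r]$ in the rows $|y|<2u$. Let $\mathcal D$ be the convex event that every visit which does not go from the left side to the right side has score at most $-Ms$. A visit from left to right has score at most $Y+2r$. The crossing that attains $Y$ extends by straight segments to a left-to-right path of score at least $Y-2r$. Hence
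$$\mathcal D\cap\{-b/2<Y\le-b/4\}\subset\mathcal G.$$
With $\Psi(t)=\mathbb P(\mathcal U\cap\mathcal D\cap\{Y\le t\})$, it suffices to show that $\Psi(-b/4)-\Psi(-b/2)\ge c\,\mathbb P(\mathcal U)$.

Let $\mathcal K$ be the increasing event that every path made of edges of $R$ has score at most $As$, and has weight at least $Ms$ if its diameter is at least $r$. By (3.4) and (2.1), we can fix $A$ so that $\mathbb P(\mathcal K)\ge1-a/2$.

Let $\mathcal B$ be the event that every path in the interior of $R$ that avoids the rows $|y|\le u$ and has height at least $u/2$ has score at most $-(2A+M)s$. It is increasing and involves no core edge. By Lemma 8, $\mathbb P(\mathcal B)\ge c$.

We claim that $\mathcal K\cap\mathcal B\subset\mathcal D\cap\{Y\le As\}$. The bound on $Y$ is immediate. A visit with an end on the top or bottom side consists of a path as in $\mathcal B$ and two other pieces, so its score is at most $-Ms$. Any other visit considered in $\mathcal D$ has nonpositive horizontal displacement and diameter at least $r$, so its score is also at most $-Ms$. This proves the claim.

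Condition on the core weights and apply the Harris inequality to the others:
$$\Psi(As)-\Psi(-b/4)\ge\mathbb P(\mathcal H\cap\mathcal K\cap\mathcal B\cap\mathcal U)\ge\mathbb P(\mathcal H\cap\mathcal K)\,\mathbb P(\mathcal B)\,\mathbb P(\mathcal U)\ge c_1\mathbb P(\mathcal U).$$
The increasing event $\{Y\le-b/4\}$ has probability at least $c$, by Lemma 8. So the Harris inequality also gives $\Psi(-b/4)\ge c_2\mathbb P(\mathcal U)$.

Since $\Psi\le\mathbb P(\mathcal U)$, the first estimate implies $\Psi(As)\ge(1+c_1)\Psi(-b/4)$. By (2.2), $\log\Psi$ is concave, so
$$\Psi(-b/2)\le(1+c_1)^{-b/(4As+b)}\,\Psi(-b/4).$$
The ratio $b/(4As+b)$ is bounded below, and the proposition follows. ∎

### Step 2. The geodesic is regular in most slabs

Let $n$ and $N=Jn$ be powers of $8$. Let $\Gamma$ be the geodesic from $0$ to $Ne_1$, and split it at the multiples of $n$ into crossings $\gamma_0,\dots,\gamma_{J-1}$ and returns $\beta_0,\dots,\beta_J$. Define $i_j$ by the condition that $\gamma_j$ starts in the rows $[i_jw_n,(i_j+1)w_n)$. Call $j$ *regular* if:

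1. $\operatorname{ht}(\gamma_j)\le Kw_n$, $X(\gamma_j)\le Ks_n$ and $|i_j|w_n\le Kw_N$;
2. the rest of $\Gamma$ avoids the columns $[jn+n/4,\,jn+3n/4]$;
3. the event of Lemma 7, with constants $6K$ and $K'$, holds in the box translated by $(jn,i_jw_n)$.

We claim that there are integers $K,K'$, **independent of $J$**, such that the expected number of regular indices is at least $J/4$ when $n$ is large.

Let $\eta_{i,j}\ge0$ depend only on the $j$-th closed slab, with $\mathbb Ee^{2\eta_{i,j}}\le2$. For an integer sequence $(i_j)$, put $V=\sum_{j=0}^{J-1}|i_j-i_{j-1}|$, where $i_{-1}=0$. For a fixed sequence, the Cauchy–Schwarz inequality for even and odd $j$ gives $\mathbb E\exp\sum_j\eta_{i_j,j}\le2^J$. Multiply by $e^{-\theta V}$, sum over all sequences and use Markov's inequality. For each $\theta>0$, with probability at least $0.99$,
$$\sum_j\eta_{i_j,j}\le\theta V+C_\theta J\qquad\text{for all sequences }(i_j).\tag{5.1}$$

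Apply this to a small multiple of $\xi_{i,j}$, the translate of $\xi_n$ by $(jn,iw_n)$. It gives $\sum_j\xi_{i_j,j}\le V/2+CJ$. Assume also that $\Omega_N$ occurs and that $X(\Gamma)\ge-Cs_N$, which has probability at least $0.98$ by (3.7). Put
$$S=\sum_j\frac{\operatorname{ht}(\gamma_j)}{w_n}+\sum_j\frac{T(\beta_j)}{s_n}.$$
By (2.1), $\operatorname{diam}\beta_j\le(T(\beta_j)+\log^2N)/\kappa$. Thus $V\le S+2J$ for the sequence defined by $\Gamma$, if $n$ is large. By (3.4),
$$-CJ\le X(\Gamma)/s_n\le\sum_j\xi_{i_j,j}+J-S\le CJ-S/2.$$
Hence $S$, $V$ and $\sum_j\xi_{i_j,j}$ are all at most $CJ$.

It follows that the first two bounds in condition 1 fail for at most $CJ/K$ indices. Every return has diameter at most $CJs_n<n/4$, so condition 2 always holds. The same argument with $n=N$ and $J=1$ shows that $\operatorname{ht}(\Gamma)\le Cw_N$ with probability at least $0.97$, which gives the third bound in condition 1.

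Fix a large $K$. By Lemma 7, choose $K'$ so that the event in condition 3 fails at a given place with probability at most $\alpha$. Apply (5.1) to $\frac12\log(1/\alpha)$ times the indicator of failure. Condition 3 then fails for at most $CJ/\log(1/\alpha)$ indices. For small $\alpha$, at least $J/2$ indices are regular with probability at least $1/2$. This proves the claim.

### Step 3. Placing detours beside the geodesic

Apply Proposition 2 with $\ell=n/2$, $Ms_\ell=(K+2K')s_n$ and $\varepsilon=\beta/28$. Let $R_{i,j}$ be the translate of $R$ by $(jn+n/4,\,(i+2K+3)w_n)$. Define two events.

- $A_{i,j}$: the index $j$ is regular and $i_j=i$.
- $D_{i,j}$: we have $i_j=i$, condition 1 holds, and there is a path $\gamma'_j$ with the same endpoints as $\gamma_j$ that crosses $R_{i,j}$ from left to right and satisfies $X(\gamma'_j)\ge X(\gamma_j)-2b$.

We show that
$$\mathbb P(D_{i,j})\ge c\,\mathbb P(A_{i,j}),\tag{5.2}$$
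with the constant $c$ of Proposition 2.

Fix the weights of all edges other than those of $R_{i,j}$. Let $\Gamma^\circ$ be the best path from $0$ to $Ne_1$ that uses no edge of $R_{i,j}$, and let $z^-,z^+$ be the endpoints of its $j$-th crossing. Let $\mathcal O$ be the event that:

- this crossing has index $i$ and satisfies condition 1;
- $z^-$ is joined to every point of the left side of $R_{i,j}$, and every point of the right side is joined to $z^+$, by paths of score at least $-K's_n$ that use no edge of $R_{i,j}$.

This event is determined by the fixed weights.

A *route* is a sequence of steps from $0$ to $Ne_1$. Each step is either a non-core edge, with its usual score, or a jump between two points of $\partial R_{i,j}$, with score $-Ms_\ell$. Let $\mathcal U$ be the event that no route has score larger than $X(\Gamma^\circ)$. Given the fixed weights, it is an increasing convex event of the non-core edges of $R_{i,j}$.

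First, $A_{i,j}\subset\mathcal O\cap\mathcal U$. Indeed, on $A_{i,j}$ the geodesic avoids $R_{i,j}$, so $\Gamma=\Gamma^\circ$ and $\mathcal O$ holds. Put $f(z)=X(0,z)$. For $z,z'\in R_{i,j}$, conditions 1 and 3 give
$$f(z')\ge f(z^-)-K's_n,\qquad f(z)\le f(z^+)+K's_n\le f(z^-)+(K+K')s_n.$$
So every jump, like every edge, has score at most the corresponding increment of $f$. Hence every route has score at most $f(Ne_1)=X(\Gamma^\circ)$.

Second, $\mathcal O\cap\mathcal U\cap\mathcal G\subset D_{i,j}$ almost surely, where $\mathcal G$ is translated to $R_{i,j}$. On $\mathcal G$, replacing each visit of a path by a jump produces a route with no smaller score. So on $\mathcal U\cap\mathcal G$ the path $\Gamma^\circ$ is the geodesic. Joining the left-to-right path of $\mathcal G$ to $z^-$ and $z^+$ gives a path $\gamma'_j$ with
$$X(\gamma'_j)\ge-b-2K's_n\ge X(\gamma_j)-b-Ms_\ell\ge X(\gamma_j)-2b.$$

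Applying Proposition 2 conditionally on the fixed weights proves (5.2).

### Step 4. The saving at one scale

Call $j$ *useful* if $D_{i_j,j}$ occurs. By (5.2) and Step 2, the expected number of useful indices is at least $cJ/4$.

For a useful $j$, let $I_j$ be the set of rows within distance $3u$ of the central row of $R_{i_j,j}$. There are at most $7u$ of them. On the event of Lemma 1 at scale $\ell$, we can modify $\gamma'_j$, without lowering its score, so that $\sum_{y\in I_j}\rho_y(\gamma_j')\ge\beta\ell$. Put
$$g_j(y)=\big(\rho_y(\gamma'_j)-2b\big)_+$$
for $y\in I_j$, and $g_j(y)=0$ in all other cases. With the defect on row $y$, replacing $\gamma_j$ by $\gamma'_j$ saves at least $g_j(y)$ whenever this is positive. Moreover,
$$\sum_yg_j(y)\ge\beta\ell-14ub=\beta\ell/2.$$
Put $g_j=0$ off the event of Lemma 1, whose probability tends to one. For large $n$ we obtain
$$\mathbb E\sum_j\sum_yg_j(y)\ge c_*N,\tag{5.3}$$
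where $c_*>0$ does not depend on $J$.

Since $3u\le w_n$, condition 1 and the position of $R_{i,j}$ also show the following. If $g_j(y)>0$, then
$$|y|\le7Kw_N,\quad\text{and every vertex of }\gamma_j\text{ is at distance between }w_n\text{ and }7Kw_n\text{ from row }y.\tag{5.4}$$

### Step 5. Adding the scales

Fix a power $\Lambda$ of $8$ with $\Lambda^{2/3}>7K$, and an integer $k_0$. For large $N$, apply Step 4 to the same geodesic $\Gamma$ at each of the scales $n=N\Lambda^{-k}$, $1\le k\le k_0$. Write $g_{k,j}$ for the resulting savings.

Fix a row $y$, and consider the crossings with $g_{k,j}(y)>0$. Those of the same scale are edge-disjoint subpaths of $\Gamma$. Those of different scales are disjoint by (5.4), because they lie in disjoint ranges of distance from row $y$. We can therefore make all the replacements at once, which gives
$$T(0,Ne_1)-T^y(0,Ne_1)\ge\sum_{k,j}g_{k,j}(y).$$
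Sum over $|y|\le7Kw_N$ and take expectations. By (5.3), the right side is at least $c_*k_0N$. By (4.1) and (3.7), each row contributes at most
$$\mathbb ET(0,Ne_1)-\mu N\le Cs_N$$
to the left side. Hence $c_*k_0N\le15KC\,w_Ns_N=15KCN$.

None of $c_*$, $K$, $C$ depends on $k_0$, so this is false for large $k_0$. Therefore $\mu'<\mu$. ∎

## References

1. D. Ahlberg, M. Damron, V. Sidoravicius, Inhomogeneous first-passage percolation. *Electron. J. Probab.* 21 (2016).
2. K. S. Alexander, G. Yıldırım, Directed polymers in a random environment with a defect line. *Electron. J. Probab.* 20 (2015).
3. R. Arratia, S. Garibaldi, A. W. Hales, The van den Berg–Kesten–Reimer operator and inequality for infinite spaces. *Bernoulli* 24 (2018).
4. R. Basu, V. Sidoravicius, A. Sly, Last passage percolation with a defect line and the solution of the slow bond problem. arXiv:1408.3464.
5. V. Beffara, V. Sidoravicius, M. E. Vares, Randomized polynuclear growth with a columnar defect. *Probab. Theory Related Fields* 147 (2010).
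6. J. van den Berg, H. Kesten, Inequalities with applications to percolation and reliability. *J. Appl. Probab.* 22 (1985).
7. J. T. Cox, R. Durrett, Some limit theorems for percolation processes with necessary and sufficient conditions. *Ann. Probab.* 9 (1981).
8. G. Giacomin, F. L. Toninelli, Smoothing effect of quenched disorder on polymer depinning transitions. *Comm. Math. Phys.* 266 (2006).
9. T. E. Harris, A lower bound for the critical probability in a certain percolation process. *Proc. Cambridge Philos. Soc.* 56 (1960).
10. A. Jacquet, Geodesics in first-passage percolation cross any pattern. *Electron. J. Probab.* 28 (2023).
11. S. A. Janowsky, J. L. Lebowitz, Finite-size effects and shock fluctuations in the asymmetric simple-exclusion process. *Phys. Rev. A* 45 (1992).
12. B. Kołodziejek, E. Sorensen, X. Zeng, KPZ and Edwards–Wilkinson scale fluctuation bounds for a generalized class of lattice growth models. arXiv:2612.24334.
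13. C. M. Newman, A surface view of first-passage percolation. *Proc. ICM Zürich 1994*, Birkhäuser (1995).
14. A. Prékopa, On logarithmic concave measures and functions. *Acta Sci. Math. (Szeged)* 34 (1973).
15. M. Spece, On the equivalence of uniform curvature and usefulness in planar first-passage percolation. arXiv:2612.47192.
16. M. Spece, A strict inequality for the time constant of planar random metrics, with an application to proposed variance bounds of order $n^{2/3}$. arXiv:2612.45403.
17. H. Kesten, Aspects of first passage percolation. *Lecture Notes in Math.* 1180, Springer (1986). Background for Section 2.2.
18. Fluctuations and curvature in planar first-passage percolation. Unrefereed draft (2026), as reported in [15].
19. Two sources and the fluctuation scale in planar first-passage percolation. Unrefereed draft, FPP-fluctuations repository (2026), as reported in [16].
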